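\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{Thm}{Theorem}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Rem}[Thm]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\K}{\mathbb K}
\newcommand{\cO}{\mathcal O}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fa}{\mathfrak a}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{Vol}
\DeclareMathOperator{\codim}{codim}

\begin{document}

\title[Multiplicity estimates and Hilbert functions]{Multiplicity
  estimates, Hilbert functions and volumes of Newton polytopes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  Suppose that the polynomials of degree at most $d$ restrict to a
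  space of dimension $H$ on a trajectory of a polynomial vector field.
  Then one of them has a zero of finite order at least $H-1$. We prove
  that this lower bound is always sharp up to a constant factor. At a
  nonsingular point the factor depends only on the dimension and on
  the degree of the field. At a singular point it also depends,
  linearly, on one local invariant. Nothing is assumed about the
  algebraic relations on the trajectory, and the D-property is not
  needed.

  The same holds for Laurent polynomials supported in any symmetric
  convex body. It follows that the multiplicity is at most a constant
  times the volume of the Newton polytope. Binyamini's estimate
  involves the volume of an enlarged polytope, which may be greater by
  an unbounded factor.
\end{abstract}

\maketitle

\section{Introduction}

Put $R=\C[x_1,\ldots,x_n]$ and fix a vector field
\[
  \xi=\sum_{i=1}^n\xi_i\frac{\partial}{\partial x_i},\qquad
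  \xi_i\in R,\quad \deg\xi_i\le\delta,\quad\delta\ge1 .
\]
By a \emph{trajectory} through $p\in\C^n$ we mean a nonconstant
$\gamma\in\C[[t]]^n$ with $\gamma(0)=p$ and
\begin{equation}\label{eq:traj}
  \xi(\gamma(t))=h(t)\gamma'(t),\qquad 0\ne h\in\C[[t]].
\end{equation}
If $\xi(p)\ne0$ this is the usual smooth integral curve. If $\xi(p)=0$
it is a separatrix, which may be singular or divergent. We write
$\mult^\gamma P=\ord_tP(\gamma(t))$, and we seek upper bounds for this
number when $P|_\gamma\ne0$.

For a bounded set $A\subset\R^n$ let $L_A$ be the span of the
monomials $x^a$ with $a\in A\cap\Z^n$. When negative exponents occur
we require $p\in(\C^*)^n$. Define the \emph{Hilbert functions}
\[
  H_\gamma(d)=\dim\{P|_\gamma:\deg P\le d\},\qquad
  H_\gamma(A)=\dim L_A|_\gamma .
\]

\begin{Rem}\label{rem:lower}
  The nonzero elements of an $H$-dimensional subspace of $\C[[t]]$
  have $H$ different orders. So no multiplicity estimate can be
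  smaller than $H_\gamma(d)-1$ in degree $d$, or smaller than
  $H_\gamma(A)-1$ on $L_A$.
\end{Rem}

\subsection{The contact constant and the main estimates}

A variety $V$ is \emph{invariant} if $\xi I_V\subset I_V$. A
trajectory has Nesterenko's \emph{D-property} with constant $\chi_0$
if the ideal of every proper invariant variety contains some $f$ with
$\mult^\gamma f\le\chi_0$. This forces $\gamma$ to be Zariski dense.
For smooth analytic trajectories with this property Binyamini
\cite{B1} proved that
\begin{align}
  \mult^\gamma P&\le(d+\tilde a_{n,\delta})^n
     +(2+\chi_0)(d+\tilde a_{n,\delta})^{n-1},\label{eq:B-pure}\\
  \mult^\gamma P&\le n!\,(3+\chi_0)\vol(\Delta+\Delta_{n,\xi})
     \qquad\text{if }p\in(\C^*)^n.\label{eq:B-toric}
\end{align}
Here $d$ is the degree of $P$ and $\Delta$ is its Newton polytope. The
shift $\tilde a_{n,\delta}$ has size $n^{O(n^2)}\delta^{n+1}$, and
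$\Delta_{n,\xi}$ is a large multiple of the Newton polytope of $\xi$.

We replace $\chi_0$ by a number defined for every trajectory. Let $\K$
be the field of formal Puiseux series in $t$. The order of a vector or
matrix over $\K$ is the least order of its entries. For a variety
$V\subset\C^n$ put
\[
  \rho_\gamma(V)=\sup\{\ord(z-\gamma):z\in V(\K)\}.
\]

\begin{Def}
  We say that $\gamma$ has \emph{contact at most $\chi$}, where $\chi$
  is a positive integer, if $\rho_\gamma(V)\le\chi$ for every
  invariant variety $V$ not containing $\gamma$. The \emph{contact
  constant} $\chi(\gamma)$ is the least $\chi$ such that, for all
  $r\ge0$, the trajectory $\gamma\times0$ of the field $\xi\times0$ on
  $\C^n\times\C^r$ has contact at most $\chi$.
\end{Def}

\begin{Prop}\label{prop:chi}
  The constant $\chi(\gamma)$ is always finite. It equals $1$ if
  $\xi(p)\ne0$. It is at most $\max(1,\chi_0)$ if $\gamma$ has the
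  D-property with constant $\chi_0$.
\end{Prop}

In the next three statements $\gamma$ is an arbitrary trajectory and
$P|_\gamma\ne0$. The constant $C_n=n^{O(n^2)}$ is explicit and depends
only on $n$.

\begin{Thm}\label{thm:pure}
  If $d\ge1$ and $\deg P\le d$, then
  \[
    \mult^\gamma P\le C_n\,\chi(\gamma)\,\lceil\delta/d\rceil^n\,H_\gamma(d).
  \]
\end{Thm}

\begin{Thm}\label{thm:toric}
  Let $p\in(\C^*)^n$, and let $K\subset\R^n$ be compact, convex and
  symmetric about the origin. If $P\in L_K$, then
  \[
    \mult^\gamma P\le C_n\,\chi(\gamma)\,\delta^n\,H_\gamma(K).
  \]
\end{Thm}

By Remark~\ref{rem:lower} these bounds have the right order of
magnitude for every $\gamma$, every $d$ and every $K$. For a
trajectory whose Zariski closure $Z$ has dimension $m<n$, the
estimates of \cite{N1,Do,B1} have the form $Cd^m$ with $C$ depending
on $Z$. Theorem~\ref{thm:pure} determines that dependence, including
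in degrees too small for the equations of $Z$ to appear.

\begin{Cor}\label{cor:volume}
  Let $p\in(\C^*)^n$, and let $P$ be a Laurent polynomial with Newton
  polytope $\Delta$. Then
  \[
    \mult^\gamma P\le C_n\,\chi(\gamma)\,\delta^n\vol(\Delta).
  \]
  If $\dim\Delta<n$, the volume is taken in the affine span of
  $\Delta$ and normalized by its integer lattice.
\end{Cor}

Thus the summand $\Delta_{n,\xi}$ can be dropped
from~\eqref{eq:B-toric}, at the cost of a larger constant in front.
Like the Bernstein--Kushnirenko number, the new bound does not change
when $\Delta$ is moved by $GL_n(\Z)$, with $\xi$ and $\gamma$ fixed.
The gain is unbounded. For example, the triangle with vertices $0$,
$(dN,d)$, $(dN+d,d)$ has area $d^2/2$ for all $N$, while its sum with
a fixed two-dimensional polygon has area at least a constant times
$dN$.

If a lattice polytope has an interior lattice point, its volume is at
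most a dimensional constant times its number of lattice points
\cite{Pi}. For Zariski dense $\gamma$, Corollary~\ref{cor:volume} is
therefore sharp up to a constant on every such polytope. The linear
dependence on $\chi(\gamma)$ is also necessary
(Remark~\ref{rem:chi-sharp}).

For dense trajectories we can also keep the leading coefficient $1$
of~\eqref{eq:B-pure}, while reducing the shift from
$n^{O(n^2)}\delta^{n+1}$ to $n^{O(n)}\delta$.

\begin{Thm}\label{thm:leading}
  There is an explicit $c_n=n^{O(n)}$ with the following property. If
  $\gamma$ is Zariski dense and $\gamma'(0)\ne0$, then every $P\ne0$
  of degree $d$ satisfies
  \[
    \mult^\gamma P\le(d+c_n\delta)^n+(2+\chi(\gamma))(d+c_n\delta)^{n-1}.
  \]
\end{Thm}

\subsection{Synopsis}

\subsubsection{Bounds by the Hilbert function}
We use the forest of cycles introduced in \cite{B1}. A variety $V$ is
cut by $\xi f$, where $f\in I_V$ and $\xi f\notin I_V$, and the step
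is repeated on the components. The difficulty is to control the
degrees.

Our key lemma (Lemma~\ref{lem:key}) is a dichotomy for an arbitrary
irreducible variety $W$. Either such an $f$ exists in degree $O(d)$,
or $W$ lies in an invariant variety $Y$ which has the same equations
of degree $d$, and whose degree is controlled by the Hilbert function
of $W$. We use the lemma twice. For $W=Z$ it supplies an ambient space
$Y$ adapted to the degree $d$, in general larger than $Z$. For the
nodes of the forest it supplies the cuts. The lemma allows a different
degree in each variable, and its constants depend only on $n$.

\subsubsection{Passing to polytopes}
The lattice points of a symmetric convex body are comparable to a box
in a suitable basis $w_1,\ldots,w_n$ of $\Z^n$. Using the monomials
$x^{w_j}$ as coordinates would make the degree of $\xi$ arbitrarily
large. We adjoin them as extra variables, so that the $w_j$ enter only
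the coefficients of the vector field. The lifted trajectory satisfies
algebraic relations of uncontrolled degree, which a bound by the
Hilbert function permits.

\subsubsection{Organization}
Section~\ref{sec:cycles} contains the local statements. In
\S\ref{sec:affine} we prove the key lemma, an estimate for several
points (Theorem~\ref{thm:box}), and Theorems~\ref{thm:pure}
and~\ref{thm:leading}. The torus is treated in \S\ref{sec:toric}, and
\S\ref{sec:remarks} records what remains open. The appendix reviews
earlier work and the sources of the arguments.

\section{Cycles and their contact with a trajectory}\label{sec:cycles}

\subsection{Samuel multiplicities}

Let $A$ be a Noetherian local ring with residue field $\C$, and let
$\fq$ be an ideal of finite colength. We write $e(\fq,A)$ for the
Samuel multiplicity; see \cite[Ch.~11]{HS}. It is additive on modules
of top dimension and depends only on the integral closure of $\fq$. It
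is the least multiplicity of a system of parameters contained in
$\fq$. If $g,\ell_1,\ldots,\ell_k$ is a system of parameters and $g$
is a nonzerodivisor, then $e((g,\ell),A)=e((\ell),A/g)$. Consequently
\begin{equation}\label{eq:cut}
  e(\fq,A)\le e(\fq,A/g)\qquad\text{for every nonzerodivisor }g\in\fq .
\end{equation}

For an irreducible variety $V$ we write $\mult_pV$ for its
multiplicity at $p$. If $g\notin I_V$, then $V\cdot V(g)$ is the cycle
of zeros of $g$ on $V$. Functions of irreducible varieties are
extended to cycles by linearity.

\subsection{Multiplicity of a cycle along a trajectory}

The following is a variant of the multiplicity defined in \cite{B1}.
We take it along the graph of $\gamma$, which is smooth even when
$\gamma$ is not. For an irreducible variety $V\ni p$ put
\[
  A_V=\C[[t,x-p]]/(I_V),\qquad
  \fq=(x_1-\gamma_1(t),\ldots,x_n-\gamma_n(t)).
\]
The ring $A_V$ is equidimensional of dimension $\dim V+1$. By
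flatness, $t$ and all $g\in R\setminus I_V$ are nonzerodivisors on it.
If $\gamma\not\subset V$, then $\fq$ has finite colength in $A_V$ and
we define
\[
  \mu_\gamma(V)=e(\fq,A_V).
\]
If $p\notin V$ we set $\mu_\gamma(V)=0$.

Additivity gives
\begin{equation}\label{eq:additive}
  e(\fq,A_V/t)=\mult_pV,\qquad e(\fq,A_V/g)=\mu_\gamma(V\cdot V(g)).
\end{equation}
The second formula holds whenever $g\notin I_V$ and
$\gamma\not\subset V\cap V(g)$.

\begin{Lem}\label{lem:local}
  Let $Y$ and $V$ be irreducible, with $\gamma\subset Y$ and
  $\gamma\not\subset V$.
  \begin{enumerate}
  \item If $P|_\gamma\ne0$, then
    $\mult^\gamma P\le\mu_\gamma(Y\cdot V(P))$.
  \item If $\dim V\ge1$, $f\in I_V$ and $g=\xi f\notin I_V$, then
    $\mu_\gamma(V)\le\mult_pV+\mu_\gamma(V\cdot V(g))$.
  \item If $\rho_\gamma(V)\le\chi$ for a positive integer $\chi$, then
    $\mu_\gamma(V)\le\chi\mult_pV$.
  \end{enumerate}
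\end{Lem}

\begin{proof}
  (1) Let $k=\dim Y$ and $A=A_Y$. Choose $\ell_1,\ldots,\ell_k\in\fq$
  forming a system of parameters of $A/P$, with
  $e(\fq,A/P)=e((\ell),A/P)=e((\ell,P),A)$. By Lech's associativity
  formula \cite{Le},
  \[
    e((\ell,P),A)=\sum_\fp e((\ell),A_\fp)\,e((P),A/\fp),
  \]
  where $\fp$ runs over the minimal primes of $(\ell)$ with
  $\dim A_\fp=k$ and $\dim A/\fp=1$. Since $\gamma\subset Y$ we have
  $A/\fq=\C[[t]]$. Hence $\fq$ is one of these primes, and its term is
  at least $\mult^\gamma P$.

  (2) We may assume $p\in V$. By~\eqref{eq:traj}, the order of
  $tg(\gamma(t))$ is at least that of $f(\gamma(t))$. The latter
  series is zero in $A_V/\fq$, so $tg\in\fq A_V$. Now~\eqref{eq:cut}
  gives
  \[
    \mu_\gamma(V)\le e(\fq,A_V/tg)=e(\fq,A_V/t)+e(\fq,A_V/g),
  \]
  and we conclude by~\eqref{eq:additive}.

  (3) Again assume $p\in V$. We check on arcs that $t^\chi$ is
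  integral over $\fq$. Let $\phi\colon A_V\to\C[[\tau]]$ be a local
  $\C$-homomorphism. If $\phi(t)=0$ there is nothing to check.
  Otherwise we may reparametrize so that $\phi(t)=\tau^q$. Then
  $z=\phi(x)$ is a point of $V(\K)$, and
  \[
    \ord_\tau\phi(\fq)=q\ord(z-\gamma)\le q\chi=\ord_\tau\phi(t^\chi).
  \]
  Therefore, by~\eqref{eq:cut} and~\eqref{eq:additive},
  \[
    \mu_\gamma(V)=e(\fq+(t^\chi),A_V)\le e(\fq,A_V/t^\chi)
    =\chi\mult_pV.\qedhere
  \]
\end{proof}

\subsection{The contact constant}

We now prove Proposition~\ref{prop:chi}. If $f\in I_V$, $z\in V(\K)$
and $\ord(z-\gamma)>0$, then $f(\gamma)=f(\gamma)-f(z)$ has order at
least $\ord(z-\gamma)$. Thus
\begin{equation}\label{eq:rho-f}
  \rho_\gamma(V)\le\mult^\gamma f\qquad\text{for all }f\in I_V .
\end{equation}

\begin{proof}[Nonsingular points]
  Let $\xi(p)\ne0$. An invariant variety $V$ through $(p,0)$ contains
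  $\gamma\times0$, because all derivatives $\xi^if$ of any $f\in I_V$
  vanish at $(p,0)$. A variety that misses this point has
  $\rho_{\gamma\times0}\le0$ by~\eqref{eq:rho-f}.
\end{proof}

\begin{proof}[The D-property]
  Let $V\subset\C^n_x\times\C^r_v$ be invariant and not contain
  $\gamma\times0$. The components of an invariant variety are
  invariant, so we may take $V$ irreducible. If $I_V\cap R\ne0$, this
  is the ideal of a proper invariant variety, and~\eqref{eq:rho-f}
  gives $\rho_{\gamma\times0}(V)\le\chi_0$.

  Otherwise $I=I_V\C(x)[v]$ is a $\xi$-stable ideal that contracts to
  $I_V$. Let $f$ belong to its reduced Gr\"obner basis. Then
  $\xi f\in I$ involves only standard monomials, so $\xi f=0$. A
  rational first integral is constant on $\gamma$, and hence constant,
  since $\gamma$ is dense. So $f\in\C[v]\cap I_V$. Some such $f$ has
  $f(0)\ne0$, since $V\not\supset\C^n\times0$. This gives
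  $\rho_{\gamma\times0}(V)\le0$.
\end{proof}

\begin{proof}[Finiteness]
  We treat $r=0$ first. Consider the derivation
  $D=t\partial_t+(t/h)\xi$ of $\K[x]$. For $y=x-\gamma(t)$ we have
  \[
    Dy=(t/h)\bigl(\xi(\gamma+y)-\xi(\gamma)\bigr),
  \]
  which vanishes at $y=0$. Apply the Hukuhara--Turrittin--Levelt
  theorem \cite[Ch.~3]{PS} to the linear part. It gives
  $G\in GL_n(\K)$ such that $w=G^{-1}y$ satisfies
  \[
    Dw=(Q+A_0)w+F(w).
  \]
  Here $Q$ is diagonal, its entries are finite sums of negative
  rational powers of $t$, and $A_0$ is a constant matrix commuting
  with $Q$. The polynomial map $F$ has no terms of degree less than
  two. Choose $\rho_0\ge0$ at least as large as the real part of each
  eigenvalue of $A_0$, and such that all coefficients of $F$ have
  order at least $-\rho_0$.

  Let $V$ be invariant with $\gamma\not\subset V$. We claim that
  $\ord w(z)\le\rho_0$ for all $z\in V(\K)$. This implies
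  \begin{equation}\label{eq:chi-bound}
    \rho_\gamma(V)\le\rho_0+\max(0,-\ord G^{-1}).
  \end{equation}
  For $\xi\times0$ we can use $G\oplus\mathrm{Id}$ and the same
  $\rho_0$, so~\eqref{eq:chi-bound} then holds for every $r$.

  Suppose that the claim fails. The function $\ord w$ is bounded above
  on $V(\K)$ by~\eqref{eq:rho-f}. It also attains its supremum.
  Indeed, on the part of $V(\K)$ where a given set of the $w_i$
  vanish, the orders of the remaining coordinates fill the rational
  points of a finite union of closed rational polyhedra
  \cite[Ch.~3]{MS}. Let $\rho>\rho_0$ be the maximum and put
  $u=t^{-\rho}w$.

  Take $s=t^{1/q}$ such that $t^\rho$, $G$ and $Q$ are defined over
  $\C((s))$, and write $Q=\sum_{j=1}^\nu Q_js^{-j}$. Let $E_j$ be the
  linear vector field in $u$ with matrix $Q_j$, and let $E_0$ be the
  one with matrix $A_0-\rho\,\mathrm{Id}$. These fields commute. Put
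  \[
    S=\C[[s]][u],\qquad J=S\cap I_V\C((s))[x].
  \]
  Then $J\cap sS=sJ$. Define derivations of $S$ by
  \[
    D_0=q^{-1}s\partial_s+E_0,\qquad D_j=E_j+sD_{j-1}\quad(1\le j\le\nu),
  \]
  where $\partial_s$ is taken with $u$ fixed. The coefficients of
  $t^{-\rho}F(t^\rho u)$ have positive order. Hence $s^\nu D$
  preserves $S$ and $J$, and it agrees with $D_\nu$ modulo
  $s^{\nu+1}$.

  We show by descending induction on $j$ that
  \begin{equation}\label{eq:descent}
    D_jJ\subset J+s^{j+1}S .
  \end{equation}
  The case $j=\nu$ has just been checked. Let $j\ge1$. On $S/s^{j+1}S$
  the operator $D_j$ preserves the degree in $u$, so it is locally
  finite over $\C$. There $E_j$ is diagonalizable, $sD_{j-1}$ is
  nilpotent, and the two commute. They are therefore the Jordan parts
  of $D_j$, and they preserve every $D_j$-stable subspace. In
  particular $sD_{j-1}J\subset J+s^{j+1}S$. Since $J\cap sS=sJ$, we
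  may divide by $s$ and obtain~\eqref{eq:descent} for $j-1$.

  The case $j=0$ says that the image $\bar J\subset\C[u]$ of $J$
  modulo $s$ is stable under $E_0$. It is a proper ideal, because
  $V(\K)$ has a point with $\ord u=0$. On homogeneous polynomials of
  positive degree, all eigenvalues of $E_0$ have negative real part.
  So the constant term of any $f\in\bar J$ is its component in the
  generalized kernel of $E_0$. This component lies in $\bar J$, and is
  therefore zero.

  Thus $u=0$ is a zero of $\bar J$. As $S/J$ is flat and of finite
  type over $\C[[s]]$, this zero is the reduction of a point defined
  over a finite extension \cite[\S10.1]{Liu}. That point of $V(\K)$
  has $\ord u>0$, contrary to the maximality of $\rho$.
\end{proof}

\begin{Rem}\label{rem:chi-sharp}
  Let $\xi=x_1\partial_1+ax_2\partial_2$ and $\gamma=(t,t^a)$, with
  $a$ a positive integer. We may take $G=\mathrm{Id}$ and $\rho_0=a$,
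  so $\chi(\gamma)\le a$. On the other hand $\mult^\gamma x_2=a$.
  Hence our bounds must grow at least linearly with $\chi(\gamma)$.
\end{Rem}

\section{Multiplicity estimates in affine space}\label{sec:affine}

Fix positive integers $d_1,\ldots,d_n$. For an integer $s\ge1$ let
$R_s$ be the space of polynomials of degree at most $sd_i$ in each
$x_i$. We assume that
\begin{equation}\label{eq:box-hyp}
  \xi_1,\ldots,\xi_n\in R_1,\qquad\text{so that}\quad
  \xi R_s\subset R_{s+1}.
\end{equation}
We identify $R_s$ with $H^0(X,\mathcal L^s)$, where
$X=(\mathbb P^1)^n$ and $\mathcal L=\cO(d_1,\ldots,d_n)$.

For an irreducible $V\subset\C^n$ let $\deg_{\mathcal L}V$ be the
degree of its closure in the embedding given by $\mathcal L$. Put
$h_V(s)=\dim R_s|_V$. For $g\in R_s\setminus I_V$ we have
\begin{equation}\label{eq:basic}
  \mult_pV\le\deg_{\mathcal L}V,\quad
  \deg_{\mathcal L}(V\cdot V(g))\le s\deg_{\mathcal L}V,\quad
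  h_V(s)\le s^nh_V(1).
\end{equation}
The last inequality holds because $R_s$ is a sum of $s^n$ monomial
multiples of $R_1$. Set
\[
  b_n=2n(n+1),\qquad B_n=b_n^{\,n+1}.
\]

\subsection{The key lemma}

We first show that a component of a zero set has reduced equations of
comparable degree at its generic point. Results of this kind are known
in projective space; compare \cite{EV,CP}.

\begin{Lem}\label{lem:generic}
  Let $V$ be an irreducible component of the common zero set of a
  subset of $R_s$. Then $I_V\cap R_{(2n+1)s}$ generates $I_V$ at the
  generic point of $V$. Moreover,
  $\deg_{\mathcal L}V\le h_V(n(2n+1)s)$.
\end{Lem}

\begin{proof}
  For the first claim we may assume $V\ne\C^n$. Let
  $\mathcal M=\mathcal L^s$, and let $\fa\subset\cO_X$ be the ideal
  sheaf generated by the given sections of $\mathcal M$. On a log
  resolution $X'\to X$ write $\fa\cO_{X'}=\cO(-\sum r_iE_i)$ and
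  $K_{X'/X}=\sum k_iE_i$.

  Consider the $E_i$ with $r_i>0$ whose image contains $V$. Each of
  them maps onto $\overline V$, since $\overline V$ is a component of
  the zero set of $\fa$. Let $c$ be the least value of $(k_i+1)/r_i$
  among them. This is the log canonical threshold of $\fa$ at the
  generic point of $V$, so $c\le\codim V\le n$. At that point the
  multiplier ideal $\mathcal J=\mathcal J(\fa^c)$ is defined by the
  conditions
  \[
    \ord_{E_i}f\ge\lfloor cr_i\rfloor-k_i
  \]
  for these $E_i$. The right side is always at most $1$, and it equals
  $1$ for some $i$. So $\mathcal J=I_V$ at the generic point of $V$.

  Since $\fa\otimes\mathcal M$ is globally generated, Nadel vanishing
  \cite[Cor.~9.4.15]{La} gives
  \[
    H^i(X,\omega_X\otimes\mathcal M^m\otimes\mathcal J)=0
    \qquad(i>0,\ m\ge n+1).
  \]
  By Mumford's regularity theorem \cite[Thm.~1.8.5]{La}, the sheaf
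  $\omega_X\otimes\mathcal M^{2n+1}\otimes\mathcal J$ is globally
  generated. So is $\omega_X^{-1}$, and hence so is
  $\mathcal M^{2n+1}\otimes\mathcal J$. This proves the first claim.

  Now let $j=\codim V\ge0$. Choose
  $f_1,\ldots,f_j\in I_V\cap R_{(2n+1)s}$ whose differentials are
  independent on a dense open set $U\subset V$. By Bertini's theorem,
  generic $f_{j+1},\ldots,f_n\in R_1$ cut $\overline V$ transversally
  in $\deg_{\mathcal L}V$ points, all lying in $U$. These points are
  simple zeros of the system $f_1=\dots=f_n=0$.

  For one such point $z$ write $f_i=\sum_l(x_l-z_l)g_{il}$, with
  divided differences $g_{il}\in R_{(2n+1)s}$. The polynomial
  $\det(g_{il})$ belongs to $R_{n(2n+1)s}$. At $z$ it equals the
  Jacobian, which is nonzero. It vanishes at every other zero $z'$ of
  the system, since $z'-z$ lies in the kernel of the matrix there. The
  determinants attached to the different points are therefore linearly
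  independent on $V$.
\end{proof}

\begin{Lem}\label{lem:key}
  Let $W\subset\C^n$ be irreducible. At least one of the following
  holds.
  \begin{enumerate}
  \item[(a)] There is $f\in I_W$ with $\xi f\in R_{B_n}\setminus I_W$.
  \item[(b)] There is an irreducible invariant variety $Y\supset W$
    such that
    \[
      I_Y\cap R_1=I_W\cap R_1\qquad\text{and}\qquad
      \deg_{\mathcal L}Y\le B_n^{\,n}\,h_W(1).
    \]
  \end{enumerate}
\end{Lem}

\begin{proof}
  Write $b=b_n$. Let $Y_s$ be the zero set of $I_W\cap R_s$, and let
  $k(s)$ be the largest dimension of a component of $Y_s$ containing
  $W$. The function $k$ is nonincreasing, with values in
  $\{0,\ldots,n\}$. So $k(s)=k(bs)$ for some
  $s\in\{1,b,\ldots,b^n\}$.

  Let $Y\supset W$ be a component of $Y_{bs}$ of this dimension. Then
  $Y$ is also a component of $Y_s$. From $W\subset Y\subset Y_{bs}$ we
  get
  \begin{equation}\label{eq:same}
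    I_Y\cap R_{bs}=I_W\cap R_{bs}.
  \end{equation}
  Since $n(2n+1)\le b$ and $bs\le B_n$, Lemma~\ref{lem:generic}
  and~\eqref{eq:basic} give
  \[
    \deg_{\mathcal L}Y\le h_Y(bs)=h_W(bs)\le B_n^{\,n}h_W(1).
  \]

  Assume that (a) fails. It remains to show that $Y$ is invariant. Let
  $f_i$ be a basis of $I_Y\cap R_{(2n+1)s}$. Then $f_i\in I_W$, and
  $\xi f_i\in R_{bs}\subset R_{B_n}$ because $b\ge2n+2$. Hence
  $\xi f_i\in I_W$, and so $\xi f_i\in I_Y$ by~\eqref{eq:same}.

  For an arbitrary $f\in I_Y$, Lemma~\ref{lem:generic} gives a
  relation $af=\sum a_if_i$ in $R$ with $a\notin I_Y$. Applying $\xi$
  we find that $a\,\xi f\in I_Y$. Thus $\xi f\in I_Y$.
\end{proof}

\subsection{The forest}

We prove the basic estimate for several points at once.

\begin{Thm}\label{thm:box}
  Assume~\eqref{eq:box-hyp}. Let $\gamma_1,\ldots,\gamma_q$ be
  trajectories of contact at most $\chi$ with the same Zariski closure
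  $Z$. Suppose that their base points $p_1,\ldots,p_q$ have distinct
  first coordinates. Then every $P\in R_1\setminus I_Z$ satisfies
  \[
    \sum_{i=1}^q\mult^{\gamma_i}P\le
    B_n^{\,2n}\,\chi\,\lceil q/d_1\rceil\,h_Z(1).
  \]
\end{Thm}

\begin{proof}
  The variety $Z$ is irreducible, and it is invariant
  by~\eqref{eq:traj}. So alternative (b) of Lemma~\ref{lem:key} holds
  for $Z$. Let $Y\supset Z$ be the variety it provides.

  We build a forest whose nodes are irreducible subvarieties of $V(P)$
  with positive weights. The roots are the terms of $Y\cdot V(P)$. A
  node $m[V]$ is a leaf if $V$ is a point, or if $V$ lies in an
  invariant variety that does not contain $Z$.

  For any other node, alternative (b) is impossible: since
  $P\in I_V\cap R_1$, it would place $V$ in an invariant subvariety of
  $V(P)$. So there is $f\in I_V$ with
  $g=\xi f\in R_{B_n}\setminus I_V$. The children of $m[V]$ are the
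  terms of the cycle $m\,V\cdot V(g)$, which may be zero.

  Let $T^k$ be the sum of the nodes at level $k$, the roots being at
  level $1$. There are at most $n$ levels. By~\eqref{eq:basic},
  \begin{equation}\label{eq:forest-deg}
    \sum_k\deg_{\mathcal L}T^k\le
    \sum_{k=1}^nB_n^{\,k-1}\deg_{\mathcal L}Y\le B_n^{\,2n}h_Z(1).
  \end{equation}

  Every leaf $V$ through $p_i$ satisfies $\rho_{\gamma_i}(V)\le\chi$.
  Only the case $V=\{p_i\}$ needs comment. This point is invariant if
  $\xi(p_i)=0$. Otherwise $\gamma_i$ is smooth and
  $\rho_{\gamma_i}(V)=1$. Now apply part (1) of Lemma~\ref{lem:local}
  to the roots, part (3) to the leaves, and part (2) to the other
  nodes. This gives
  \begin{equation}\label{eq:forest-mult}
    \mult^{\gamma_i}P\le\chi\sum_k\mult_{p_i}T^k .
  \end{equation}

  Finally, every irreducible $V$ satisfies
  \begin{equation}\label{eq:points}
    \sum_i\mult_{p_i}V\le\lceil q/d_1\rceil\deg_{\mathcal L}V .
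  \end{equation}
  If $x_1$ is constant on $V$, then $V$ contains at most one $p_i$,
  and the sum is at most $\deg_{\mathcal L}V$. Otherwise cut $V$ by
  $\prod_i(x_1-x_1(p_i))\in R_{\lceil q/d_1\rceil}$. By~\eqref{eq:cut}
  this does not lower the multiplicity at any $p_i$. As $x_1$ is
  constant on each resulting component, \eqref{eq:points} follows from
  the first case and~\eqref{eq:basic}.

  Combining~\eqref{eq:forest-deg}, \eqref{eq:forest-mult}
  and~\eqref{eq:points} proves the theorem.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:pure}]
  Apply Theorem~\ref{thm:box} with $q=1$ and all $d_i=\max(d,\delta)$.
  The exponents in $[0,\lfloor d/n\rfloor]^n$ have total degree at
  most $d$. Since $\lfloor d/n\rfloor+1\ge(d+1)/n$, the exponents of
  $R_1$ are covered by $(n\lceil\delta/d\rceil)^n$ translates of this
  cube by nonnegative integer vectors. Hence
  $h_Z(1)\le(n\lceil\delta/d\rceil)^nH_\gamma(d)$.
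\end{proof}

\subsection{The leading coefficient for dense trajectories}

Put $k_n=2^nn!$ and $c_n=n^2k_nB_n$. In this subsection $\deg$ is the
ordinary degree. The second case in the next proof is Nesterenko's
argument \cite{N1,N2}, a version of which appears in \cite{B1}. The
gain comes from the first case.

\begin{Lem}\label{lem:shift}
  Let $W\ne\C^n$ be irreducible and contained in no proper invariant
  variety. Let $e$ be the least degree of a nonzero element of $I_W$.
  Then there is $f\in I_W$ with $\xi f\notin I_W$ and
  $\deg\xi f\le e+c_n\delta$.
\end{Lem}

\begin{proof}
  Write $k=k_n$, and let $Q\in I_W$ have degree $e$. Suppose first
  that $e\le nk\delta$. Apply Lemma~\ref{lem:key} with all
  $d_i=nk\delta$. Alternative (b) would place $W$ in an invariant
  subvariety of $V(Q)$. So (a) holds, and
  $\deg\xi f\le nB_n\cdot nk\delta=c_n\delta$.

  Now let $e>nk\delta$. It suffices to show that $\xi^lQ\notin I_W$
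  for some $l\le nk$, since we can then take the least such $l$ and
  $f=\xi^{l-1}Q$. Suppose the contrary. The ideals
  \[
    J_i=(Q,\xi Q,\ldots,\xi^{ik}Q),\qquad 0\le i\le n,
  \]
  lie in $I_W$ and are generated in degree at most $2e$. Compare
  dimensions as in Lemma~\ref{lem:key}, noting that they now lie in
  $\{0,\ldots,n-1\}$. We find $i<n$ and a common component
  $U\supset W$ of $V(J_i)$ and $V(J_{i+1})$. Let $j=\codim U$.

  As $U$ is not invariant, there is $\phi\in I_U$ with
  $\xi\phi\notin I_U$. Let $\cO$ be the localization of $R$ at $I_U$.
  The Leibniz rule gives
  $\xi^k(J_i\cO)\subset J_{i+1}\cO\subset I_U\cO$, whereas
  $\xi^k(\phi^k)\equiv k!(\xi\phi)^k$ modulo $I_U$. So
  $\phi^k\notin J_i\cO$, and $\cO/J_i\cO$ has length at least $k+1$.
  Apply the refined B\'ezout theorem \cite[\S12.3]{Fu} to $j$ generic
  linear combinations of the generators of $J_i$. It yields
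  \[
    (k+1)\deg U\le(2e)^j .
  \]
  On the other hand, $I_U$ has no nonzero element of degree less than
  $e$. Chardin's upper bound for the Hilbert function \cite{Ch} then
  gives
  \[
    \frac{e^n}{n!}\le\binom{e-1+n}{n}\le
    \deg U\binom{e-1+n-j}{n-j}\le e^{n-j}\deg U .
  \]
  Hence $k+1\le2^jn!\le k$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:leading}]
  Build the forest of Theorem~\ref{thm:box} with $Y=Z=\C^n$, taking
  the cuts from Lemma~\ref{lem:shift}. Every node lies in $V(P)$, so
  all cuts have degree at most $N=d+c_n\delta$. Thus $\deg T^k\le N^k$.
  If $\lambda_k$ is the total degree of the leaves at level $k$, the
  same induction gives $\sum_k\lambda_kN^{-k}\le1$.

  Apply Lemma~\ref{lem:local} as before. The points contribute at most
  $N^n$, since $\mu_\gamma(\{p\})=1$. The leaves of positive dimension
  contribute at most
  $\chi(\gamma)\sum_{k<n}\lambda_k\le\chi(\gamma)N^{n-1}$. The other
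  nodes contribute at most $\sum_{k<n}N^k\le2N^{n-1}$.
\end{proof}

\section{Multiplicity estimates in the torus}\label{sec:toric}

In this section $p\in(\C^*)^n$. Monomials are then units along
$\gamma$. So multiplying by a monomial changes neither multiplicities
nor Hilbert functions. A Laurent vector field becomes polynomial after
such a multiplication, so the results cover those fields as well.

\subsection{Supports in a progression}

\begin{Prop}\label{prop:gap}
  Let $w_1,\ldots,w_r\in\Z^n$, let $e_1,\ldots,e_r$ be positive
  integers, and put
  $G=\{\sum_jk_jw_j:k_j\in\Z,\ 0\le k_j\le e_j\}$. If $P\in L_G$ and
  $P|_\gamma\ne0$, then
  \[
    \mult^\gamma P\le
    B_{n+r}^{\,2(n+r)}\,\chi(\gamma)\,(\delta+2)^n\,H_\gamma(G).
  \]
\end{Prop}

\begin{proof}
  Let $\eta=x_1\cdots x_n\,\xi$ and $\omega_j=\eta(x^{w_j})/x^{w_j}$.
  The $\omega_j$ and the coefficients of $\eta$ are polynomials of
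  degree at most $\delta+1$ in each variable, whatever the size of the
  $w_j$. On $\C^n_x\times\C^r_u$ consider the field and trajectory
  \[
    \tilde\eta=\eta+\sum_j\omega_j(x)u_j\frac{\partial}{\partial u_j},
    \qquad\tilde\gamma=(\gamma,\gamma^{w_1},\ldots,\gamma^{w_r}).
  \]

  We claim that $\tilde\gamma$ has contact at most $\chi(\gamma)$. The
  map
  \[
    \Phi(x,u)=(x,\ u_1x^{-w_1}-1,\ldots,u_rx^{-w_r}-1)
  \]
  is an automorphism of $\Omega=(\C^*)^n\times\C^r$. It sends
  $\tilde\eta$ to $\eta\times0$ and $\tilde\gamma$ to $\gamma\times0$.
  Let $V$ be $\tilde\eta$-invariant and not contain $\tilde\gamma$.
  Then the closure $V'$ of $\Phi(V\cap\Omega)$ is
  $(\xi\times0)$-invariant and does not contain $\gamma\times0$. If
  $z\in V(\K)$ and $\ord(z-\tilde\gamma)>0$, then $\Phi(z)\in V'(\K)$.
  Since $\Phi$ is regular at $\tilde\gamma(0)$,
  \[
    \ord(z-\tilde\gamma)\le\ord(\Phi(z)-\gamma\times0)\le\chi(\gamma).
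  \]
  This proves the claim.

  Apply Theorem~\ref{thm:box} to $\tilde\gamma$, with degrees
  $\delta+1$ in the $x_i$ and $e_j$ in $u_j$.
  Condition~\eqref{eq:box-hyp} holds for $\tilde\eta$. We can write
  $P=\tilde P(x^{w_1},\ldots,x^{w_r})$ with $\tilde P(u)\in R_1$, and
  then $\mult^\gamma P=\mult^{\tilde\gamma}\tilde P$. Finally,
  $R_1|_{\tilde\gamma}$ is a sum of $(\delta+2)^n$ monomial multiples
  of $L_G|_\gamma$.
\end{proof}

\subsection{A lemma on convex bodies}

We need a standard discrete form of John's theorem; compare
\cite[Ch.~3]{TV}.

\begin{Lem}\label{lem:john}
  Let $K\subset\R^n$ be compact, convex and symmetric about the
  origin. There is a set $G$ as in Proposition~\ref{prop:gap}, with
  $r=n$, such that $K\cap\Z^n$ lies in an integer translate of $G$,
  and $G$ is covered by $(2n(n!)^2)^n$ integer translates of
  $K\cap\Z^n$.
\end{Lem}

\begin{proof}
  After a slight thickening that adds no lattice points, $K$ is the
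  unit ball of a norm. By Mahler's version of Minkowski's second
  theorem \cite[Ch.~VIII]{Ca}, the lattice $\Z^n$ has a basis
  $w_1,\ldots,w_n$ with $\vol(K)\prod_j\|w_j\|\le2^nn!$.

  Let $a=\sum k_jw_j\in K$. The cross-polytope with vertices $\pm a$
  and $\pm w_j/\|w_j\|$, $j\ne i$, lies in $K$. Its volume is
  $2^n|k_i|/(n!\prod_{j\ne i}\|w_j\|)$. Therefore
  $|k_i|\,\|w_i\|\le\kappa$, where $\kappa=(n!)^2$.

  Put $m_i=\lfloor1/(n\|w_i\|)\rfloor+1$ and $e_i=2n\kappa m_i-1$.
  Then $|k_i|<n\kappa m_i$, so $K\cap\Z^n$ lies in a translate of $G$.
  Moreover $G$ is a union of $(2n\kappa)^n$ translates of
  $\{\sum k_iw_i:k_i\in\Z,\ 0\le k_i<m_i\}$. This last set lies in $K$
  by the triangle inequality.
\end{proof}

\subsection{Proofs of the toric estimates}

\begin{proof}[Proof of Theorem~\ref{thm:toric}]
  Take $G$ from Lemma~\ref{lem:john}. A monomial multiple of $P$ lies
  in $L_G$, and $H_\gamma(G)\le(2n(n!)^2)^nH_\gamma(K)$. Now apply
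  Proposition~\ref{prop:gap}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:volume}]
  We may assume that $0\in\Delta$ and $m=\dim\Delta\ge1$. Then
  $P\in L_K$ for the symmetric lattice polytope $K=\Delta-\Delta$. In
  the span of $\Delta$, the inequalities of Blichfeldt and of
  Rogers--Shephard state that
  \[
    \#(K\cap\Z^n)\le m!\vol(K)+m,\qquad
    \vol(K)\le\binom{2m}{m}\vol(\Delta).
  \]
  Since $m!\vol(K)\ge1$, we get
  $H_\gamma(K)\le\#(K\cap\Z^n)\le4^n(n+1)!\vol(\Delta)$. The claim
  follows from Theorem~\ref{thm:toric}.
\end{proof}

\section{Concluding remarks}\label{sec:remarks}

The strongest statement one could ask for is that a Laurent polynomial
with $k$ terms has multiplicity $O(k)$ along a fixed trajectory in the
torus, whatever its support. We have not proved this. For plane
algebraic curves, Koiran and Skomra \cite{KS} obtained a bound of
order $k^2$.

Our method gives the linear bound for supports of small doubling.
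Suppose that $A\subset\Z^n$ and $\#(A+A)\le\sigma\,\#A$. By Freiman's
theorem \cite[Ch.~5]{TV}, $A$ lies in a translate of a progression of
rank $O_\sigma(1)$ and size $O_\sigma(\#A)$.
Proposition~\ref{prop:gap} then gives
\[
  \mult^\gamma P\le C(n,\delta,\sigma)\,\chi(\gamma)\,\#A
  \qquad(P\in L_A,\ P|_\gamma\ne0).
\]
A simple case that is left open is $P=f(x_1)+x_3g(x_2)$ with $f$ and
$g$ of degree $N$. Its Newton polytope has $2N+2$ lattice points and
volume $N^2/6$, so Corollary~\ref{cor:volume} gives only $O(N^2)$.

We also do not know the best constants. For a fixed smooth dense
trajectory, Remark~\ref{rem:lower} and Theorem~\ref{thm:leading} leave
the coefficient of $d^n$ between $1/n!$ and $1$. For large dilates of
a fixed polytope, the constant in~\eqref{eq:B-toric} is smaller than
the one in Corollary~\ref{cor:volume}.

\appendix
\section{Earlier work and sources of the arguments}

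\subsection{Earlier estimates}
At nonsingular points, Nesterenko \cite{N1} proved a bound
$C_\gamma d^m$, where $m$ is the dimension of the Zariski closure of
$\gamma$. Gabrielov \cite{Ga} proved a bound of order $d^{2n}$ that is
uniform in the trajectory. Binyamini \cite{B2} lowered this to order
$d^n$, and gave a toric version, again in terms of an enlarged Newton
polytope.

At singular points, the estimates of Nesterenko \cite{N2}, Dolgalev
\cite{Do}, Zorin \cite{Zo} and Binyamini \cite{B1} assume a form of
the D-property. A global form is assumed in the recent arithmetic zero
estimates of Binyamini and Salant \cite{BS}. Take $x_1$ as the time
variable in Theorem~\ref{thm:box}, with $d_1=d_z$ and
$d_2=\dots=d_n=d_x$. The trivial bound for $h_Z(1)$ then gives the
order of magnitude $(d_z+q)d_x^{n-1}$ of the estimate for several
points in \cite{N2,B1}.

\subsection{Sources}
The forest, the use of Samuel multiplicities and the three local
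inequalities of Lemma~\ref{lem:local} are adapted from \cite{B1},
which in turn builds on Nesterenko's work. Vanishing theorems were
applied to degrees of equations by Esnault and Viehweg \cite{EV}. The
lower bound for the Hilbert function in Lemma~\ref{lem:generic} is a
multidegree analogue of a result of Chardin and Philippon \cite{CP}.
Finding a common component in a descending chain of zero sets is a
standard step in zero estimates \cite{Ph}. Replacing a variety by a
larger one adapted to the degree is familiar from the polynomial
method \cite{Wa}. Treating monomials as solutions of differential
equations of bounded degree goes back to the theory of fewnomials
\cite{Kh}.

\end{document}
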